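# Universality of the dissipative spectral form factor and the perimeter law for non-Hermitian random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that complex i.i.d. matrices with continuous entries have the dissipative spectral form factor of the Ginibre ensemble, through the dip, the ramp, the Heisenberg crossover and the entire plateau. We also prove that the variance of the number of eigenvalues in a bulk domain Ω is asymptotic to √N·Per(Ω)/(2π^{3/2}). This establishes the conjectured class I hyperuniformity, with its sharp constant. Both results rest on an estimate of the pair correlation function at all distances.

## 1. Results

Let $\chi$ be a complex random variable with $\mathbb E\chi=\mathbb E\chi^2=0$, $\mathbb E|\chi|^2=1$, all moments finite, and a density in $L^{1+\mathfrak a}(\mathbb C)$ for some $\mathfrak a>0$. Let $X$ be $N\times N$ with independent entries distributed as $N^{-1/2}\chi$, and let $\lambda_j$ be its eigenvalues. Write $\rho_1,\rho_2$ for the correlation functions with respect to Lebesgue measure, and set
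$$L(f)=\sum_jf(\lambda_j),\qquad \mathcal T(z,w)=\rho_1(z)\rho_1(w)-\rho_2(z,w).$$
Thus
$$\operatorname{Cov}(L(f),L(g))=\int f\bar g\rho_1-\iint f(z)\overline{g(w)}\,\mathcal T(z,w).\tag{1}$$
For a complex time $k$ put $T=|k|$, $e_k(z)=e^{i\operatorname{Re}(\bar kz)}$ and $Z(k)=L(e_k)$. The *dissipative spectral form factor* (DSFF) is $\mathbb E|Z(k)|^2$.

### Previous work

Li, Prosen and Chan [LPC] introduced the DSFF, computed it for Ginibre matrices, and conjectured its universality. Akemann, Byun and Oh [ABO] obtained complete asymptotics for the Gaussian elliptic ensemble. In the Ginibre case the dip occurs at $T\asymp N^{2/5}$ and the plateau begins at $T\asymp N^{1/2}$. For general i.i.d. matrices, Cipolloni and Grometto [CG] reached $T\ll N^{2/7}$, which is before the dip, and conjectured the ramp.

Cipolloni, Erdős and Kolupaiev [CEK] bounded the number variance of a macroscopic bulk domain by $N^{39/40+\epsilon}$ and conjectured the order $\sqrt N$. Lachièze-Rey [LR] obtained the bound $R^{1+o(1)}$, averaged over the centre, for discs whose radius is $R<N^{1/8}$ mean spacings.

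Bulk universality at bounded microscopic distances is due to Maltsev and Osman [MO]. Central limit theorems for smooth statistics are due to Cipolloni, Erdős and Schröder [CES1, CES2].

### New results

**Theorem 1 (dip, ramp and plateau).** For every $\alpha>0$ there is $c>0$ such that, uniformly for $N^\alpha\le T<\infty$,
$$\operatorname{Var}Z(k)=(1+O(N^{-c}))\,N\big(1-e^{-T^2/4N}\big),$$
$$\mathbb EZ(k)=\frac{2NJ_1(T)}T+O\big(N^{-c}\min(T,\sqrt N)\big).$$
Consequently
$$\mathbb E|Z(k)|^2=(1+O(N^{-c}))\Big[\frac{4N^2J_1(T)^2}{T^2}+N\big(1-e^{-T^2/4N}\big)\Big].\tag{2}$$

Together with [CG, Lemma 1] for $T\le N^\alpha$, this gives (2), with error $o(1)$, along every sequence $T\to\infty$.

Define
$$V_N(f)=\frac{N^2}{2\pi^2}\iint|f(z)-f(w)|^2e^{-N|z-w|^2}=\frac1{4\pi^3}\int|\hat f(q)|^2S_N(q)\,d^2q,\tag{3}$$
where $S_N(q)=N(1-e^{-|q|^2/4N})$.

**Theorem 2 (perimeter law).** Fix $\delta,\epsilon>0$. Uniformly over all bounded measurable $f$ supported in $|z|\le1-\delta$,
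$$\operatorname{Var}L(f)=(1+O(N^{-1/2}))V_N(f)+O(N^\epsilon\|f\|_\infty^2).$$
In particular, let $\Omega$ be a bounded Lipschitz domain, let $0\le a<1/2$, and suppose that $\Omega_N=z_0+N^{-a}\Omega$ lies in $|z|\le1-\delta$. Then
$$\operatorname{Var}\#\{j:\lambda_j\in\Omega_N\}=(1+o(1))\frac{\sqrt N\operatorname{Per}(\Omega_N)}{2\pi^{3/2}}.$$

**Theorem 3 (pair correlations at all distances).** Fix $D$. After $\rho_1$ and $\mathcal T$ are changed by $O(N^{-D})$ in $L^1$, the following holds for every $\epsilon>0$, uniformly for $\delta\ge N^{-1/4}$ and $|z|,|w|\le1-\delta$:
$$\rho_1(z)=N/\pi+O(\delta^{-C}N^\epsilon),$$
$$\mathcal T(z,w)=\frac{N^2}{\pi^2}e^{-N|z-w|^2}+O\Big(\delta^{-C}\big(N^\epsilon+N^{3/2}e^{-N|z-w|^2/2}\big)\Big).$$
The exponent $C$ does not depend on $\epsilon$.

Some continuity assumption is necessary in Theorem 1. If $\chi$ has finite support, the DSFF is almost periodic and returns arbitrarily close to $N^2$. We do not treat real or elliptic ensembles.

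### Method

For matrices with a Gaussian component we start from the exact formula of [MO]. We bound its analytic continuation in the eigenvalue positions, all the way to the spectral edge. This shows that $\rho_2$ is smooth on scales much larger than the eigenvalue spacing, apart from one Gaussian term at the diagonal. The local circular law then identifies the smooth part.

To remove the Gaussian component, we combine moment matching, in the spirit of Tao and Vu [TV], with a Kac–Rice formula for a single row. This compares correlation functions in total variation to any polynomial accuracy. A different use of Kac–Rice formulas for non-Hermitian matrices appears in [F].

## 2. A reference ensemble

*Negligible* means $O(N^{-D})$ for every $D$, uniformly in the other parameters. We write $\operatorname{tr}=N^{-1}\operatorname{Tr}$, $\delta(z)=|1-|z||$ and $r_*=N^{-1/2}\log N$. The unit disc is $\mathbb D$. For $2\times2$ matrices, $|\cdot|$ is the Hilbert–Schmidt norm.

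**Lemma 4.** For each $n_*\ge2$ there are $t\in(0,1)$ and a finitely supported $\chi_0$ such that $\chi_0+\sqrt t\,g$ has the same mixed moments as $\chi$ up to order $n_*$. Here $g$ is an independent standard complex Gaussian.

*Proof.* The moment vector of $\chi$ is interior to the convex hull of the moment vectors of point masses. Otherwise a separating hyperplane would give a nonzero polynomial $P\ge0$ with $\mathbb EP(\chi,\bar\chi)\le0$, which is impossible for a law with a density. Gaussian convolution acts on moment vectors by an invertible affine map that tends to the identity as $t\to0$. For small $t$, the preimage of our vector is therefore still in the convex hull. ∎

Fix $n_*$ and $t$, and put $s=1-t$ and $u=N/t$. Constants may depend on these choices. Let
$$\widetilde X=A+\sqrt t\,G,$$
where $A$ and $G$ are independent and have i.i.d. entries $N^{-1/2}\chi_0$ and $N^{-1/2}g$.

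Identify $w\in\mathbb C$ with $(w,\bar w)\in\mathbb C^2$. For $\omega\in\mathbb C^2$ set
$$H_\omega(B)=(B^*-\omega_2)(B-\omega_1),\qquad H_\omega=H_\omega(A),\qquad \psi(a;\omega)=\operatorname{tr}\log(H_\omega+a)-a/t.$$
Primes on $\psi$ denote derivatives in $a$.

### Known inputs

**Spectral radius and local circular law** [AEK, §2]. For every $\epsilon>0$, the spectral radius of $\widetilde X$ exceeds $1+N^{-1/2+\epsilon}$ with negligible probability. If $f\in C^2$ is supported in a fixed disc and $\|\Delta f\|_\infty\le N^C$, then for $\widetilde X$
$$\Big\|L(f)-\frac N\pi\int_{\mathbb D}f\Big\|_{L^2(\mathbb P)}\le CN^\epsilon(1+\|\Delta f\|_1).\tag{4}$$

**Estimates for $A$.** Let $r_0=(1+\sqrt s)/2$. Outside an event of negligible probability,
$$\|A\|\le3,\qquad\sup_{|w|\ge r_0}\|(A-w)^{-1}\|\le C,\qquad|\psi(a;w)-\psi^\infty(a;w)|\le N^{-9/10},\tag{5}$$
the last for $|w|\le2$ and $N^{-1}\le a\le2$. Here
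$$\psi^\infty=\log(s+1/m)-sam^2-a/t,\qquad \frac1m=a(1+sm)+\frac{|w|^2}{1+sm},\quad m>0,$$
and $\partial_a\psi^\infty=m-1/t$. The norm bound is classical and the resolvent bound is [AEKN, Lemma 6.1]. The last bound comes from the averaged local law for the Hermitization at $i\eta$, whose error is $N^\epsilon/(N\eta)$ [CES1, Theorem 3.1], integrated over $\eta\ge\sqrt a$.

Call $A$ *good* if (5) holds. Let $X^\circ$ be $\widetilde X$ conditioned on $A$ being good. The spectral radius bound and (4) also hold for $X^\circ$. In the rest of this section and in §§3–5, $A$ is a fixed good matrix, and all estimates are uniform in $A$.

### The phase function

On the compact set $\Gamma=\{(t^2(1-|w|^2),w):|w|\le1\}$ we have $c\le H_w+a\le C$, by (5). On $\Gamma$ we also have $m=1/t$, and the $m$-derivative of the equation for $m$ is $-t^2(1+s-2s|w|^2)\ne0$. Hence $\psi$ and $\psi^\infty$ are bounded and holomorphic in a fixed complex neighbourhood of $\Gamma$.

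Apply the two-constants theorem successively in $a$, $\operatorname{Re}w$ and $\operatorname{Im}w$, and then Cauchy's estimate. On a smaller fixed neighbourhood, $\psi-\psi^\infty$ and its derivatives are $O(N^{-1/2})$. Put $\mathsf a(\omega)=t^2(1-\omega_1\omega_2)$. Up to errors $O(N^{-1/2})$ we obtain
$$\psi'(\mathsf a(\omega);\omega)=0,\qquad\psi(\mathsf a(\omega);\omega)=\omega_1\omega_2-1,\qquad\psi'(0;\omega)=\frac1{\omega_1\omega_2-s}-\frac1t.\tag{6}$$
The first two hold near the closed disc and the third near the unit circle.

Fix a small $c_0>0$. For $|w|\le1+c_0$ put $a_w=t^2(1-|w|^2)_+$ and $\psi_w=\psi(a_w;w)$. Since $\psi''\le-c$ on bounded intervals, (6) gives, for $0\le a\le C$,
$$\psi(a;w)\le\psi_w-c(a-a_w)^2-c(|w|-1)_+a+C/N.\tag{7}$$

Let $\kappa>0$ be a small constant. Call $\omega$ *admissible for $w$* in either of the following cases.

* **Type I:** $|w|\le1-r_*$ and $|\omega-w|\le\kappa\delta(w)$. Put $a_\omega=\mathsf a(\omega)$ and $\gamma=(a_\omega/a_w)^{1/2}$.
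* **Type II:** $\delta(w)\le c_0$ and $\omega=(we^{i\vartheta},\bar we^{-i\vartheta})$, with $\vartheta\in\mathbb C$ and $|\vartheta|\le\kappa$. Put $a_\omega=a_w$ and $\gamma=1$.

Write $\psi_\omega=\psi(a_\omega;\omega)$. In both cases $\gamma=1+O(\kappa)$, and (6) gives
$$\gamma^2\psi'(a_\omega;\omega)=\psi'(a_w;w)+O(N^{-1/2}),\qquad\operatorname{Im}\psi'(a_\omega;\omega)=O(N^{-1/2}).\tag{8}$$

We will also use two determinant bounds. Suppose that $M_1-M_2$ has bounded rank and $\|M_i\|\le R$, where $R\ge1$. Then, for $0<\eta\le1$,
$$\begin{aligned}|\det M_1|&\le(1+2R\|M_2^{-1}\|)^C|\det M_2|,\\ |\det M_1|&\le(R/\eta)^C\det(M_2M_2^*+\eta)^{1/2}.\end{aligned}\tag{9}$$
The first follows by factoring out $M_2$, and the second by interlacing of singular values. A compression of bounded codimension, extended by the identity, is such a perturbation.

## 3. Exact formulas

On the unit sphere of an $n$-dimensional complex space, let $\nu$ be the uniform measure of total mass $u^{n-1}/(n-1)!$. For orthonormal $v_1,v_2$, let $A_1,A_2$ be the compressions of $A$ to $v_1^\perp$ and $\{v_1,v_2\}^\perp$. Define $\widetilde X_1,\widetilde X_2$ likewise. Set
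$$\mathcal I_{z,\omega}[P]=\int d\nu(v_1)\,e^{-uv_1^*H_zv_1}\int_{v_2\perp v_1}d\nu(v_2)\,e^{-uv_2^*H_\omega(A_1)v_2}P(v_1,v_2),$$
$$F_1(\omega)=\mathbb E_G\det H_\omega(\widetilde X_1),\qquad F(z,\omega)=\mathbb E_G\big[\det H_z(\widetilde X_2)\det H_\omega(\widetilde X_2)\big].$$
The partial Schur decomposition [MO, §§4–5] gives, conditionally on $A$,
$$\rho_1(w)=\frac u\pi\int e^{-uv_1^*H_wv_1}F_1(w)\,d\nu,\qquad\rho_2(z,w)=\frac{u^2}{\pi^2}|z-w|^2\,\mathcal I_{z,w}[F(z,w)].\tag{10}$$
Here $v_1,v_2$ are Schur vectors spanning the two eigenvectors. Restricting the integral counts only those pairs of eigenvalues whose Schur vectors obey the restriction. Replacing $(w,\bar w)$ by $\omega$ extends both formulas to entire functions.

Let $Q$ be a $2\times2$ matrix of independent complex Gaussians of variance $1/u$. The Gaussian duality formula (see [G], [MO, §5]) reads
$$F(z,\omega)=\mathbb E_Q\det\begin{pmatrix}Q\otimes I&\mathbf Y\\-\tilde{\mathbf Y}&Q^*\otimes I\end{pmatrix},\tag{11}$$
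where $\mathbf Y=\operatorname{diag}(A_2-z,A_2-\omega_1)$ and $\tilde{\mathbf Y}=\operatorname{diag}(A_2^*-\bar z,A_2^*-\omega_2)$. Indeed, when the determinants are written as Grassmann integrals, averaging over $G$ and averaging over $Q$ produce the same quartic term. The analogous formula for $F_1$ has a scalar $Q$.

By Jacobi's identity, compressing an invertible $d\times d$ block matrix $M$ to $\mathbb C^d\otimes v^\perp$ multiplies its determinant by $\det[v^*(M^{-1})_{ij}v]_{i,j\le d}$. Hence, on the sphere, $F$ is a polynomial of bidegree $(4,4)$ in $(v_2,\bar v_2)$, and $F_1$ is one of bidegree $(2,2)$ in $(v_1,\bar v_1)$.

**Lemma 5.** In dimension $N$ or $N-1$ the following hold.

(a) If $H$ is Hermitian, $b\in\mathbb R$ and $0<H+b\le C$, then
$$\int e^{-uv^*Hv}d\nu\le CN^{-1/2}e^{ub}/\det(H+b).$$

(b) Let $\omega$ be admissible, let $B\in\{A,A_1\}$, and suppose $\operatorname{Re}(H_\omega(B)+a_\omega)\ge m_0$ with $0<m_0\le1$. For $P$ of bidegree $(d,d)$ with $d\le4$,
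$$\Big|\int e^{-uv^*H_\omega(B)v}P\,d\nu\Big|\le Cm_0^{-C}N^{-1/2}e^{-N\operatorname{Re}\psi_\omega}\sup_{|v|=1}|P|.$$

*Proof.* Polar coordinates and Laplace inversion give, when $\operatorname{Re}(H+b_0)>0$,
$$\int e^{-uv^*Hv}P\,d\nu=\frac1{2\pi}\int_{\mathbb R}\frac{e^{ub}\langle P\rangle_b}{\det(H+b)}\,dy,\qquad b=b_0+iy.\tag{12}$$
Here $\langle P\rangle_b$ is given by Wick's rule with covariance $\Sigma=(u(H+b))^{-1}$. Part (a) follows from $\int(1+cy^2)^{-(N-1)/2}dy\le CN^{-1/2}$.

For (b), take $b_0=a_\omega$. Expanding $\Sigma$ in singular vectors and polarizing $P$ gives
$$|\langle P\rangle_b|\le C(\operatorname{Tr}|\Sigma|)^d\sup|P|\le Cm_0^{-d}\sup|P|.$$
By (9), we may replace $B$ by $A$ in the determinant, at the cost of a factor $(C(1+|y|)/m_0)^C$. With $M=H_\omega+a_\omega$,
$$\frac d{dy}\frac1N\log|\det(M+iy)|=-\operatorname{Im}\operatorname{tr}M^{-1}+y\operatorname{Re}\operatorname{tr}[M^{-1}(M+iy)^{-1}].$$
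The first term is $O(N^{-1/2})$, by (8). The coefficient of $y$ is bounded below for bounded $y$, because $M$ is within $O(\kappa)$ of $H_w+a_w$. For large $y$, use $|\det(M+iy)|\ge(|y|-C)^N$. Altogether,
$$|\det(M+iy)|\ge c\,|\det M|\,(1+y^2)^{cN}.$$
Integration in $y$ proves (b). ∎

## 4. Separated points

**Lemma 6.** Let $|z|,|w|\le1+c_0$ and $\theta=|z-w|$. Fix $K\ge1$ and take $\kappa$ small. Uniformly in $v_1,v_2$:

(a) $F(z,w)\le N^Ce^{N(\psi_z+\psi_w)}$.

(b) If $\theta\ge\max(r_*,\delta(w)/K)$, and $\omega$ is admissible for $w$ with $|\omega-w|\le K\kappa\theta$, then $|F(z,\omega)|\le N^Ce^{N(\psi_z+\operatorname{Re}\psi_\omega)}$.

(c) $|F_1(\omega)|\le N^Ce^{N\operatorname{Re}\psi_\omega}$ for every admissible $\omega$.

*Proof.* **Step 1: contours.** For a polynomial $P$ and $\operatorname{Re}\gamma^2>0$,
$$\int e^{-u|q|^2}P(q,\bar q)\,d^2q=\gamma^2\int e^{-u\gamma^2|q|^2}P(\gamma q,\gamma\bar q)\,d^2q.$$
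Apply this to the entries $Q_{ij}$ in (11), with
$$\gamma_{11}=1,\qquad\gamma_{22}=\gamma,\qquad\gamma_{12}=e^{i\beta},\qquad\gamma_{21}=e^{-i\beta},$$
where $\beta$ is small and real. Let $\mathbb M$ be the resulting block matrix, with $A$ in place of $A_2$. We pass between $A_2$ and $A$ by (9).

The integrand is at most $(C+C|Q|)^{4N}e^{-u|Q|^2/2}$, so we may restrict to $|Q|\le C$.

**Step 2: a global bound.** First take $\omega=w$, $\gamma=1$ and $\beta=0$. Put $\Lambda=\operatorname{diag}(a_z,a_w)$ and
$$\mathcal E=|QQ^*-\Lambda|^2+|Q^*Q-\Lambda|^2,\qquad p=|Q_{12}|^2+|Q_{21}|^2,\qquad\varsigma=(|z|-1)_++(|w|-1)_+.$$
The four diagonal blocks of $\mathbb M\mathbb M^*$ have the spectra of
$$H_z+(QQ^*)_{11},\quad H_w+(QQ^*)_{22},\quad H_z+(Q^*Q)_{11},\quad H_w+(Q^*Q)_{22}.$$
Its blocks $(1,2),(3,4),(1,4),(2,3)$ are the identity times
$$(QQ^*)_{12},\quad(Q^*Q)_{12},\quad(w-z)Q_{12},\quad(z-w)Q_{21}.$$
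Fischer's inequality bounds the determinant by the product of the diagonal determinants. Keeping one pair of blocks together and taking a Schur complement gains a factor $e^{-cN|x|^2}$, where $xI$ is their off-diagonal block. Choose the largest of the four and apply (7). For $0\le\eta\le1$ this gives
$$\frac1{2N}\log\det(\mathbb M\mathbb M^*+\eta)-\frac{|Q|^2}t\le\psi_z+\psi_w-c\big(\mathcal E+(\theta^2+\varsigma)p\big)+C\Big(\eta+\frac1N\Big).\tag{13}$$
Taking $\eta=1/N$ proves (a).

Now assume the hypotheses of (b). Then $a_z,a_w\le C\theta$, so $|Q|^2\le C(\theta+\sqrt{\mathcal E})$. Put $\mathcal D=\mathcal E+\theta p$. Considering the cases $\mathcal E\le\theta^2$ and $\mathcal E>\theta^2$ separately, we find
$$p|Q|^2+(|Q_{22}|^2-a_w)^2\le C\mathcal D.\tag{14}$$

**Step 3: localization.** Choose small constants in the order $\eta_0,\theta_0,|\beta|,\kappa$. If $\theta<\theta_0$, let $\mathcal N=\{|Q|\le\eta_0\}$. In this case both points are near the unit circle. If $\theta\ge\theta_0$, let $\mathcal N$ be the $\eta_0$-neighbourhood of the diagonal matrices with $QQ^*=\Lambda$.

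Outside $\mathcal N$ we have $\mathcal E+\theta^2p\ge c(\eta_0,\theta_0)>0$. Turning on $\beta,\gamma,\omega$ changes $\mathbb M\mathbb M^*$ and $\sum\gamma_{ij}^2|Q_{ij}|^2$ by $O(|\beta|+\kappa)$. So (9) and (13), with $\eta=O(|\beta|+\kappa)$, bound this part of the integral by $Ce^{N(\psi_z+\psi_w-c)}$. That suffices, since $\psi_\omega=\psi_w+O(\kappa)$.

On a fixed complex neighbourhood of $\mathcal N$, the matrix $\mathbb M$ has bounded inverse. Hence
$$\varphi=\frac1N\log\det\mathbb M-\frac1t\sum_{i,j}\gamma_{ij}^2|Q_{ij}|^2$$
is analytic there, with bounded derivatives. Write
$$\varphi=\psi(|Q_{11}|^2;z)+\psi(\gamma^2|Q_{22}|^2;\omega)+\varphi_{\rm off}.$$
The function $\varphi_{\rm off}$ vanishes for diagonal $Q$. It is even in $Q$, and also even in the pair of off-diagonal entries, by conjugation with block sign matrices. In particular $\varphi_{\rm off}=O(p)$. When $\theta<\theta_0$, expansion at $Q=0$ gives
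$$\varphi_{\rm off}=\mu_{12}e^{2i\beta}|Q_{12}|^2+\mu_{21}e^{-2i\beta}|Q_{21}|^2+\varphi_4,\qquad\varphi_4=O(p|Q|^2),$$
with $\mu_{12}=\psi'(0;(z,\omega_2))$ and $\mu_{21}=\psi'(0;(\omega_1,\bar z))$. The bounds on $\varphi_{\rm off}$ and $\varphi_4$ persist under differentiation in $\beta,\gamma,\omega$.

**Step 4: the choice of $\beta$.** Keep $\omega=w$ and $\gamma=1$. We claim that, for a suitable $\beta$,
$$\operatorname{Re}\varphi\le\psi_z+\psi_w-c\mathcal D+C/N\quad\text{on }\mathcal N.\tag{15}$$

If $\theta\ge\theta_0$, take $\beta=0$ and use (13).

Next suppose $\theta<\theta_0$ and $\big||z|-|w|\big|\ge\theta/2$. Take $\beta=0$ again. Either $\varsigma\ge c\theta$, in which case (13) suffices, or $|a_z-a_w|\ge c\theta$. In the latter case the identity
$$\Lambda Q-Q\Lambda=(\Lambda-QQ^*)Q-Q(\Lambda-Q^*Q)$$
gives $\theta^2p\le C\mathcal E|Q|^2$. If $\mathcal E\le\theta^2$, this yields $\theta p\le C\mathcal E$. If $\mathcal E>\theta^2$, the same bound follows from $p\le|Q|^2\le C\sqrt{\mathcal E}$. So (13) suffices here too.

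In the remaining case $|\operatorname{Im}(z\bar w)|\ge c\theta$. By (6) and $\theta\ge r_*$,
$$\mu_{21}=\overline{\mu_{12}},\qquad|\mu_{12}|\le C\theta,\qquad|\operatorname{Im}\mu_{12}|\ge c\theta.$$
At $\beta=0$, the derivative $\partial_\beta$ is $i$ times a real vector field in $Q$. If moreover $z=w$, then $\det\mathbb M=\det(QQ^*\otimes I+I\otimes H_z)>0$, so $\varphi_4$ is real. It follows that $\operatorname{Re}\partial_\beta\varphi_4|_{\beta=0}=O(\theta p|Q|^2)$ for general $z,w$. Taylor's formula and (14) now give
$$\operatorname{Re}\varphi(\beta)-\operatorname{Re}\varphi(0)\le-2\beta\,p\operatorname{Im}\mu_{12}+C|\beta|\eta_0^2\theta p+C\beta^2\mathcal D.$$
Take $\beta$ small and nonzero, with the sign of $\operatorname{Im}\mu_{12}$. Together with (13), this proves (15).

**Step 5: complex $\omega$.** Passing from $(w,1)$ to $(\omega,\gamma)$ changes $\varphi_{\rm off}$ by $O(\kappa p)$ if $\theta\ge\theta_0$, and by $O(\kappa\theta p+\kappa p|Q|^2)$ otherwise. Both are $O(\kappa\mathcal D)$.

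With $x=|Q_{22}|^2-a_w$, we have
$$\psi(\gamma^2|Q_{22}|^2;\omega)-\psi_\omega=\gamma^2\psi'(a_\omega;\omega)\,x+x^2h,$$
where $h$ is Lipschitz in $(\omega,\gamma)$. By (8), this expression changes by $O(N^{-1/2}|x|+\kappa x^2)$. For small $\kappa$, (14) and (15) therefore give $\operatorname{Re}\varphi\le\psi_z+\operatorname{Re}\psi_\omega+C/N$ on $\mathcal N$. This proves (b).

For (c), $Q$ is a scalar and there is no $\varphi_{\rm off}$. Use (7) in place of (13), localize near $|Q|^2=a_w$, and apply the preceding paragraph. ∎

## 5. Nearby points

**Lemma 7.** There is $\kappa_1>0$ with the following property. Let $|z|\le1-r_*$ and $\delta=\delta(z)$. There is a function $\mathcal A_z$, holomorphic and bounded by $N^C$ on $|\omega-z|\le\kappa_1\delta$, such that for $|w-z|\le\kappa_1\delta/2$,
$$\rho_2(z,w)=\mathcal A_z(w)\big(1-e^{-N|z-w|^2}\big)+O\big(\delta^{-C}N^{3/2}e^{-N|z-w|^2/2}\big).$$

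*Proof.* **Step 1: reduction to one variable.** Let $U$ be Haar distributed on $U(2)$. Let $S$ be independent of $U$, with density $Cu^4e^{-u\operatorname{Tr}S}$ on positive $2\times2$ matrices. For small $\tilde J$, Hua's Cauchy formula [H] gives
$$\mathbb E\,e^{\operatorname{Tr}(JU+\tilde JU^*S)}=\mathbb E_U\big[e^{\operatorname{Tr}JU}\det(I-\tilde JU^*/u)^{-2}\big]=e^{\operatorname{Tr}(J\tilde J)/u}.$$
Thus $(U,U^*S)$ and $(Q,Q^*)$ give the same expectation to every holomorphic polynomial. By (11),
$$F(z,w)=\mathbb E_U\Phi\big(\operatorname{diag}(z,w),\,U\operatorname{diag}(\bar z,\bar w)U^*\big),$$
where, suppressing tensor products with identities,
$$\Phi(Z_1,Z_2)=\mathbb E_S\det\big[S+(A_2^*-Z_2)(A_2-Z_1)\big].$$
The polynomial $\Phi$ is invariant under simultaneous conjugation. By classical invariant theory, it depends only on $\operatorname{Tr}Z_i$, $\det Z_i$ and $\operatorname{Tr}Z_1Z_2$. Let $\Phi_{\omega,y}$ be its value at
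$$Z_1=\begin{pmatrix}z&\xi\\0&\omega_1\end{pmatrix},\qquad Z_2=\begin{pmatrix}\bar z&0\\-\xi&\omega_2\end{pmatrix},\qquad y=\xi^2.$$
The pair appearing in $F(z,w)$ has the same invariants as this one when $\omega=w$ and $y=|U_{12}|^2|z-w|^2$. Since $|U_{12}|^2$ is uniform on $[0,1]$,
$$\rho_2(z,w)=\int_0^{|z-w|^2}\varrho(w,y)\,dy,\qquad\varrho(\omega,y):=\frac{u^2}{\pi^2}\mathcal I_{z,\omega}[\Phi_{\omega,y}].\tag{16}$$

**Step 2: the critical value.** Put
$$\Psi=N^{-1}\log\det[S+(A^*-Z_2)(A-Z_1)]-\operatorname{Tr}S/t.$$
This is holomorphic in a fixed neighbourhood of $(S,Z_1,Z_2)=(a_zI,zI,\bar zI)$. At that point its $S$-gradient is $O(N^{-1/2})$ and its $S$-Hessian is $\psi''(a_z;z)\operatorname{Tr}(dS^2)$. Hence it has a unique nearby critical point $S_*(Z_1,Z_2)$. The critical value $\Psi_*$ is holomorphic and invariant under unitary conjugation.

For diagonal $Z_1,Z_2$, uniqueness makes $S_*$ diagonal. Then $\Psi_*$ is a sum of two scalar critical values, each of the form $\psi(\mathsf a(\omega);\omega)+O(1/N)$.

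Put $E_1=Z_1-z$ and $E_2=Z_2-\bar z$. The quadratic Taylor polynomial of $\Psi_*$ is a combination of $1$, $\operatorname{Tr}E_i$, $\operatorname{Tr}E_i\operatorname{Tr}E_j$ and $\operatorname{Tr}E_iE_j$. Testing on traceless diagonal matrices and using (6) shows that the coefficient of $\operatorname{Tr}E_1E_2$ is $1+O(N^{-1/2})$. For our triangular pair, $\Psi_*$ is even in $\xi$. Therefore
$$\Psi_*=\psi_z+\psi_\omega-y\,\sigma(\omega,y)+O(1/N),\qquad\sigma=1+O(N^{-1/2}+|\omega-z|+|y|),\tag{17}$$
with $\sigma$ holomorphic.

**Step 3: the $S$-integral.** Let $|\omega-z|,|\xi|\le\kappa_1\delta$, so that $|S_*-a_z|\le C\kappa_1\delta$. Deform the contour by
$$S\mapsto S'=S+\phi(S)(S_*-a_z).$$
Here the cutoff $\phi$ equals one on $|S-a_z|\le c\delta$ and is supported in $|S-a_z|\le2c\delta$, inside the positive cone. The Jacobian is bounded, and $S'-S_*=S-a_z+O(\kappa_1|S-a_z|)$.

On a small fixed ball about $a_z$, Taylor's formula at $S_*$ thus gives
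$$\operatorname{Re}\Psi(S')\le\operatorname{Re}\Psi_*-c|S-a_z|^2.$$
Outside that ball the matrix in $\Psi$ is within $O(\kappa_1)$ of $S+H_z\ge0$. By (7) and (9), that region contributes $O(e^{N(2\psi_z-c)})$ when $\kappa_1$ is small. Integrating over the four real coordinates of $S$ gives $|\Phi_{\omega,y}|\le CN^2e^{N\operatorname{Re}\Psi_*}$.

The determinant in $\Phi$ is that of a block matrix as in (11), so $\Phi_{\omega,y}$ has bidegree $(4,4)$ in $v_2$. Lemma 5, with $m_0=c\delta$, and (17) yield
$$|\varrho(\omega,y)e^{Ny\sigma(\omega,y)}|\le C\delta^{-C}N^3\qquad\text{for }|y|\le y_0:=\kappa_1^2\delta^2.$$

**Step 4: conclusion.** Define $\mathcal A_z(\omega)=\int_0^{y_0}\varrho(\omega,y)\,dy$. Since $|\sigma-1|\le1/4$, it is bounded by $N^C$. Put $\theta=|z-w|$. Schwarz's lemma in $y$, together with (17), gives for $0\le y\le y_0$
$$|\varrho(w,y)-\varrho(w,0)e^{-Ny}|\le C\delta^{-C}N^3(N^{-1/2}+\theta)e^{-2Ny/3}.$$
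Integrate this over $[0,y_0]$ and over $[\theta^2,y_0]$, and eliminate $\varrho(w,0)$. Since $\theta^2\le y_0/4$, we get
$$\int_{\theta^2}^{y_0}\varrho(w,y)\,dy=\mathcal A_z(w)e^{-N\theta^2}+O(\delta^{-C}N^{3/2}e^{-N\theta^2/2}).$$
Now use (16). ∎

Averaging over good $A$ shows that Lemma 7 also holds for $X^\circ$.

## 6. Regularity of the correlation functions

Call a function *$r$-regular* if it is a negligible function plus a smooth function whose derivatives of order $n$ are $O_n(N^Cr^{-n})$, with $C$ independent of $n$.

**Proposition 8.** Fix $\epsilon>0$ and let $r\ge N^{-1/2+\epsilon}$. The following hold uniformly for $X^\circ$.

(a) Let $B\subset\mathbb D$ be a disc of radius $r$ at distance at least $r$ from $\partial\mathbb D$. Then $\rho_1$ is $r$-regular on $B$. So is $\mathcal T(z,\cdot)$, provided $|z|\le1+c_0$ and $\operatorname{dist}(z,B)\ge r$.

(b) Let $\delta(z),|1-R|\le r\le c_0$. Then $\vartheta\mapsto\rho_1(Re^{i\vartheta})$ is $r$-regular. So is $\vartheta\mapsto\mathcal T(z,Re^{i\vartheta})$ on any arc where $|z-Re^{i\vartheta}|\ge r$.

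*Proof.* It suffices to prove regularity of $\rho_1$ and $\rho_2$ for each good $A$, and then average. By (10) and Lemmas 5(b) and 6(c), $|\rho_1(\omega)|\le N^C$ at admissible points. Cauchy's estimate gives the claims about $\rho_1$.

(a) If $B\subset\{|w-z|\le\kappa_1\delta(z)/2\}$, use Lemma 7. Otherwise every $w\in B$ satisfies $\delta(w)\le K|z-w|$, with $K=1+6/\kappa_1$. For $\omega$ of type I we have $\operatorname{Re}(H_\omega(A_1)+a_\omega)\ge c\delta(w)$. Lemmas 5 and 6(b) then give $|\rho_2(z,\omega)|\le N^C$, and Cauchy's estimate applies.

(b) Let $w=Re^{i\vartheta}$. We need the same bound for $\omega$ of type II with $|\omega-w|\le\kappa r$. The only new issue is that $A_1-w$ may be nearly singular.

Write $R_w=(A-w)^{-1}$. By (5), (6) and Vitali's theorem, $\operatorname{tr}H_\omega^{-1}\to(\omega_1\omega_2-s)^{-1}$ locally uniformly on the connected set $|\omega_1|,|\omega_2|>r_0$. Taking a divided difference in $\omega_1$ gives
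$$\operatorname{tr}(R_wH_z^{-1})=\frac{-\bar z}{(w\bar z-s)(|z|^2-s)}+o(1).$$
Since $c_0$ is small, there are a constant $c_1>0$ and a unimodular $\zeta$ such that $W=\operatorname{Re}(\zeta R_w)$ satisfies $t\operatorname{tr}[W(H_z+a_z)^{-1}]\ge2c_1$.

If $v_1^*Wv_1\ge c_1$, then
$$(A_1-w)^{-1}=\Big(R_w-\frac{R_wv_1v_1^*R_w}{v_1^*R_wv_1}\Big)\Big|_{v_1^\perp}$$
is bounded. Lemma 5(b) applies with $m_0=c$, so these $v_1$ contribute at most $N^C$.

For the other $v_1$, Lemma 5(a) with a small fixed $x>0$ gives
$$\int_{v_1^*Wv_1<c_1}e^{-uv_1^*H_zv_1}d\nu\le\frac{Ce^{uxc_1+ua_z}}{\det(H_z+a_z+xW)}\le Ce^{-N\psi_z-cN}.$$
The corresponding $v_2$-integral is at most $N^Ce^{N\psi_z+C\kappa N}$ in modulus. To see this, replace $\omega$ by $w$ in the Gaussian weight, and use Lemma 6(b), (9), and Lemma 5(a) with $b=a_w+1/N$. For small $\kappa$, these $v_1$ contribute $O(e^{-cN})$. ∎

## 7. Removing the Gaussian component

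**Proposition 9.** For every $D$, if $n_*$ is large enough, then $\|\rho_j^X-\rho_j^{X^\circ}\|_{L^1}=O(N^{-D})$ for $j=1,2$.

*Proof.* Call a plane in $\mathbb C^N$ *flat* if the projection of every coordinate vector onto it has norm less than $N^{-1/8}$. Let $\mu^X$ be the intensity measure of the ordered pairs of eigenvalues whose eigenvectors span a flat plane.

**Step 1: $\mu^{\widetilde X}$ has mass $N(N-1)$, up to a negligible error.** We may assume that $A$ is good and $|z|,|w|\le1+N^{-1/3}$. A plane that is not flat has $|v_i(l)|^2\ge N^{-1/4}/2$ for some $i\in\{1,2\}$ and some coordinate $l$. The indicator of this event is at most
$$\exp\big(\tfrac u2N^{-1/2}|v_i(l)|^2-cN^{1/4}\big).$$
Insert this in (10), and use Lemma 6(a), (9) and Lemma 5(a). Take $b=a_z+N^{-1/2}$ and $b=a_w+N^{-1/2}$ in the two sphere integrals. The rank-one term lowers a determinant by a factor of at most two. By (6), the shifts of $b$ cost at most $e^{CN^{1/6}}$. The total is $O(e^{-cN^{1/4}})$.

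**Step 2: Kac–Rice for one row.** Replace the rows of $X$ by those of $\widetilde X$ one at a time. Condition on all rows except the $j$th, which we call $x$. Let $\mathsf v(z)$ be the vector of cofactors of that row in the matrix minus $z$. It does not depend on $x$, and the characteristic polynomial is
$$\mathsf d(z)=(x-ze_j)^{\mathsf T}\mathsf v(z).$$
Almost surely the eigenvalues are simple, and none is an eigenvalue of the $j$th principal minor. So at each eigenvalue $\mathsf v(z)$ is a nonzero eigenvector.

Let $\mathcal O$ be the open set of $(z,w)$ satisfying two conditions:

* $\mathsf v(z)$ and $\mathsf v(w)$ span a flat plane;
* the point $x_0$ of least norm in $\{x:\mathsf d(z)=\mathsf d(w)=0\}$ has $|x_0|<2$.

A flat pair of eigenvalues outside $\mathcal O$ forces $|x|\ge2$, which has negligible probability.

For $(z,w)\in\mathcal O$, let the columns of $V\in\mathbb C^{N\times2}$ be an orthonormal basis of the plane. Let $J$ be the Gram determinant of $\mathsf v(z),\mathsf v(w)$. Let $P(x)$ be the quadratic polynomial $\mathsf d'(z)\mathsf d'(w)$ evaluated at $x_0+\Pi x$, where $\Pi$ projects orthogonally onto $\ker V^{\mathsf T}$. The conditional pair intensity on $\mathcal O$ is
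$$J^{-1}\,\mathbb E_x\big[\boldsymbol\delta(V^{\mathsf T}(x-x_0))\,|P(x)|^2\big],\tag{18}$$
where $\boldsymbol\delta$ is the Dirac mass and the expectation is defined by Fourier inversion.

To justify (18), take $f\in C_c(\mathcal O)$ and use approximate identities in
$$\iint f(z,w)\,\boldsymbol\delta(\mathsf d(z))\,\boldsymbol\delta(\mathsf d(w))\,|\mathsf d'(z)\mathsf d'(w)|^2.$$
By the area formula, these integrals are bounded by $N^2\|f\|_\infty$ and converge to the sum over pairs of roots. The Fourier integrability proved in Step 3 shows that their expectations converge to the integral of $f$ against (18).

Now apply (18) with $x$ a standard Gaussian vector. The intensity is then $\pi^{-2}e^{-|x_0|^2}\|P\|^2/J$, where the Gaussian $L^2$-norm $\|P\|$ dominates every coefficient of $P$. There are at most $N^2$ pairs of roots. Hence, whatever the other rows are,
$$\int_{\mathcal O}\|P\|^2/J\le CN^2.\tag{19}$$

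**Step 3: a local limit estimate.** Let $M$ be a monomial of degree at most four in $x,\bar x$. We claim that the two row laws give values of $\mathbb E[\boldsymbol\delta(V^{\mathsf T}(x-x_0))M]$ that differ by $O(N^{C-n_*/16})$, with $C$ absolute.

Up to a fixed power of $N$, this expectation is an integral over $\zeta\in\mathbb C^2$ of a phase times $\prod_l h_l((V\zeta)_l)$. All but at most four of the $h_l$ equal the characteristic function $h$ of the unscaled entry law. The others are derivatives of $h$ of order at most four, up to constant factors.

If $|\zeta|\le N^{1/16}$, flatness gives $|(V\zeta)_l|\le N^{-1/16}$. By moment matching, the two products differ by $O(N^{1-(n_*-3)/16})$.

If $|\zeta|>N^{1/16}$, flatness gives
$$\sum_l\min(|(V\zeta)_l|^2,1)\ge\min(|\zeta|^2,N^{1/4})\ge N^{1/8}.$$
For both laws, $|h(y)|\le e^{-c\min(|y|^2,1)}$. Also $h\in L^q$ for some integer $q$, by Hausdorff–Young.

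Deleting boundedly many rows of $V$ leaves $\det V^*V\ge1/2$. By Cauchy–Binet, we can therefore choose $q$ disjoint pairs of rows, avoiding the exceptional indices, whose $2\times2$ determinants have modulus at least $1/N$. By Hölder's inequality, the product of these $2q$ factors has $L^1$-norm $O(N^2)$. The product of the remaining factors is $O(e^{-cN^{1/8}})$. This proves the claim.

**Step 4: conclusion.** Sum over monomials and rows, using (19). We obtain
$$\|\mu^X-\mu^{\widetilde X}\|_{\rm TV}=O(N^{C-n_*/16}).$$
By Step 1, $\mu^X$ therefore has mass $N(N-1)-O(N^{C-n_*/16})$. So pairs that are not flat can be ignored for $X$ as well. Conditioning on good $A$ costs a negligible error. This proves the case $j=2$, and integrating out one variable gives $j=1$. ∎

It now suffices to prove Theorems 1–3 for $X^\circ$.

## 8. Proofs of Theorems 3 and 2

Choose a real smooth function $g$, supported in $2\le|x|\le3$, with integral one and vanishing moments up to a high order. For a scale $r$ put
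$$g_w=d^{-2}g((\cdot-w)/d),\qquad d=N^{-\epsilon}r.$$
If $h$ is $r$-regular on a disc of radius $cr$ about $w$, Taylor's formula gives
$$h(w)=\int hg_w+O(N^{-10}),\qquad\|g_w\|_1\le C,\qquad\|\Delta g_w\|_1\le Cd^{-2}.\tag{20}$$

**Proof of Theorem 3.** Let $\epsilon$ be small. Proposition 8(a), (20) and (4) give
$$\rho_1=N/\pi+O(N^{3\epsilon}\delta^{-2}).$$

Put $d=N^{-\epsilon}\delta$. If $|z-w|\ge d$, apply (20) in each variable in turn, with $r=d/10$. The two test functions have disjoint supports, so (1) and (4) give
$$\mathcal T(z,w)=-\operatorname{Cov}(L(g_z),L(g_w))+O(N^{-10})=O(N^{10\epsilon}\delta^{-4}).\tag{21}$$
This remains valid for $|z|,|w|\le1-\delta/2$.

If $|z-w|<d$, consider $h=\rho_1(z)\rho_1(\cdot)-\mathcal A_z(\cdot)$, which is $\delta$-regular near $z$. Apply (20) with $r=\delta$. The support of $g_w$ is at distance at least $d$ from $z$, and there $h-\mathcal T(z,\cdot)$ is negligible, by Lemma 7. So (21) gives $h(w)=O(N^{10\epsilon}\delta^{-4})$. Substitute this and the estimate for $\rho_1$ into Lemma 7, and rename $\epsilon$. ∎

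**Proof of Theorem 2.** We prove more. If $\delta\ge N^{-1/5}$ and $f$ is supported in $|z|\le1-\delta$, then
$$\operatorname{Var}L(f)=(1+O(\delta^{-C}N^{-1/2}))V_N(f)+O(\delta^{-C}N^\epsilon\|f\|_\infty^2).\tag{22}$$

Assume $\|f\|_\infty=1$. Let $\phi$ be a smooth cutoff that equals one on $|z|\le1-\delta/2$ and is supported in $|z|\le1-\delta/4$. By (1),
$$\operatorname{Var}L(f)=\frac12\iint|f(z)-f(w)|^2\phi(z)\phi(w)\mathcal T(z,w)+\operatorname{Cov}(L(|f|^2),L(\phi)).$$
Insert Theorem 3 in the first term. The cutoffs can be dropped from the Gaussian terms at negligible cost, and (3) gives $V_{N/2}(f)\le V_N(f)$. So the first term has the form (22).

For the second term, take a fixed cutoff $\phi_1$ that equals one near $\overline{\mathbb D}$ and is supported in $|z|\le1+c_0$. Then $L(\phi_1)=N$ outside an event of negligible probability. Up to a negligible error, the covariance is therefore $\int|f|^2h$, where
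$$h(z)=\int\mathcal T(z,w)(\phi_1-\phi)(w)\,d^2w.$$
By Proposition 8(a) and the symmetry of $\mathcal T$, the function $h$ is $\delta$-regular near the support of $f$. Now (20), (1) and (4) give $h=O(\delta^{-C}N^\epsilon)$, after renaming $\epsilon$. This proves (22).

For a Lipschitz domain, $|\Omega\triangle(\Omega+x)|=\int_{\partial\Omega}|x\cdot n|+o(|x|)$ as $x\to0$. Also $\int|x\cdot n|e^{-N|x|^2}d^2x=\sqrt\pi N^{-3/2}$ for a unit vector $n$. Hence
$$V_N(1_\Omega)\sim\frac{\sqrt N\operatorname{Per}(\Omega)}{2\pi^{3/2}}.$$
Finally, $V_N(1_{\Omega_N})=V_{N^{1-2a}}(1_\Omega)$ by scaling. Take $\epsilon<1/2-a$. ∎

## 9. Proof of Theorem 1

Assume $\alpha<1/2$. Put $\ell=\min(T,\sqrt N)$, so that $S_N(k)\asymp\ell^2$. Choose $b>0$ small compared with $\alpha$, and then $\epsilon<b/12$. Set
$$\delta_0=N^{-b},\qquad r=N^\epsilon/\ell.$$

On $|z|\le1+r$, take a smooth radial partition $1=\phi_{\rm in}+\phi_{\rm mid}+\phi_{\rm edge}$ with the following properties:

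* $\phi_{\rm in}$ varies on scale $\delta_0$, equals one on $|z|\le1-2\delta_0$, and is supported in $|z|\le1-\delta_0$;
* $\phi_{\rm mid}$ is supported in $4r\le1-|z|\le2\delta_0$;
* $\phi_{\rm edge}$ varies on scale $r$ and is supported in $\delta(z)\le5r$.

Eigenvalues with $|z|>1+r$ occur with negligible probability.

**The interior.** The function $\sqrt{S_N}$ is $\frac12$-Lipschitz. So (3) gives
$$\sqrt{V_N(e_k\phi_{\rm in})}=\sqrt{S_N(k)/\pi}\,\|\phi_{\rm in}\|_2+O(\|\nabla\phi_{\rm in}\|_2).$$
Since $\|\phi_{\rm in}\|_2^2=\pi+O(\delta_0)$ and $b$ is small, (22) yields
$$\operatorname{Var}L(e_k\phi_{\rm in})=(1+O(N^{-c}))S_N(k).\tag{23}$$

**A bound for small pieces.** Suppose that $|\nabla^n\phi|\le C_nr^{-n}$ for all $n\ge0$, and that $M$ discs of radius $r$ cover the support of $\phi$. Then
$$\Big\|L(e_k\phi)-\frac N\pi\int_{\mathbb D}e_k\phi\Big\|_{L^2(\mathbb P)}\le CN^{3\epsilon}M.\tag{24}$$
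For $T\le\sqrt N$ this is (4), since $\|\Delta(e_k\phi)\|_1\le CT^2r^2M$. For $T>\sqrt N$, dominate $|\phi|$ by $M$ smooth bumps and apply (4) to each, using $Nr^2=N^{2\epsilon}$.

**The middle annulus.** Split $\phi_{\rm mid}$ into $O(\delta_0r^{-2})$ smooth pieces supported in discs of radius $r$, with bounded overlap. If two discs are at distance at least $r$, the covariance of the corresponding statistics is negligible. This follows from (1), Proposition 8(a) and repeated integration by parts, since each integration gains $(Tr)^{-1}\le N^{-\epsilon}$.

Each piece has $O(1)$ remaining neighbours. So (24) gives
$$\operatorname{Var}L(e_k\phi_{\rm mid})\le CN^{6\epsilon}\delta_0\ell^2.\tag{25}$$

**The edge.** Split $\phi_{\rm edge}$ into $O(1/\delta_0)$ pieces, using a smooth angular partition at scale $\delta_0$. For each piece, the bound (24) is at most $CN^{3\epsilon}\delta_0\ell$.

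Call a piece *stationary* if its support meets $|\sin(\arg z-\arg k)|\le\delta_0$. There are $O(1)$ stationary pieces. On any other piece, an angular integration by parts against a $\delta_0$-regular function gains a factor $(T\delta_0^2)^{-1}\le N^{-\alpha/2}$.

Apply Proposition 8(b) at scale $\delta_0$. It shows that two pieces at distance at least $\delta_0$ have negligible covariance, unless both are stationary. Only $O(1/\delta_0)$ pairs remain, so
$$\operatorname{Var}L(e_k\phi_{\rm edge})\le CN^{6\epsilon}\delta_0\ell^2.\tag{26}$$

Since $N^{6\epsilon}\delta_0\le N^{-b/2}$, estimates (23), (25) and (26), together with Cauchy–Schwarz, prove the variance formula.

**The mean.** Let $\phi$ be $\phi_{\rm in}$, $\phi_{\rm mid}$, or a nonstationary edge piece. By Proposition 8 and the same integrations by parts, both $\int e_k\phi\rho_1$ and $N\int_{\mathbb D}e_k\phi$ are negligible. The stationary pieces are controlled by (24). Therefore
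$$\mathbb EZ(k)=\frac N\pi\int_{\mathbb D}e_k+O(N^{3\epsilon}\delta_0\ell)=\frac{2NJ_1(T)}T+O(N^{-c}\ell).$$

Formula (2) follows, because $2|x|\ell\le x^2+\ell^2$ for $x=2NJ_1(T)/T$. Since $|e_k|=1$, Proposition 9 transfers these estimates to $X$ uniformly in $k$. ∎
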